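\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bfD}{{\mathbf D}}
\newcommand{\bfN}{{\mathbf N}}
\newcommand{\bfT}{{\mathbf T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sbm}[1]{\left[\begin{smallmatrix} #1 \end{smallmatrix}\right]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

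\title[Undecidability of $\mu$-synthesis]{Undecidability of $\mu$-synthesis and of structured Nevanlinna--Pick interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pick's theorem reduces interpolation by contractive matrix functions on the unit disk to the positivity of a single matrix. Replacing the norm by a structured singular value $\mu$ leads to the $\mu$-synthesis problem. The search for an analogue of Pick's theorem in this setting gave rise to the function theory and dilation theory of the symmetrized bidisk and the tetrablock. We show that the general problem has no algorithmic solution. (i) For a fixed commutative algebra of upper triangular matrices, the structured Nevanlinna--Pick problem with the two nodes $0$ and $1/2$ is undecidable. (ii) When $\mu$ is the spectral radius, no algorithm distinguishes model-matching problems of optimal value $0$ from those of optimal value at least $1$, even for polynomial data of fixed size and degree. (iii) Simultaneous stabilizability of a fixed number of linear systems of fixed size is undecidable. It follows that $\mu$-synthesis admits no semialgebraic solvability criterion, no computable bound on the degree of a solution, and no effective criterion in terms of spectral sets or normal dilations.
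\end{abstract}

\maketitle

\section{Introduction}

Let $\cE$ be a linear subspace of the space $\bC^{N\times N}$ of complex matrices. The {\em structured singular value} of a matrix $W$ relative to $\cE$ is
$$
\mu_\cE(W)=\big(\inf\{\|\Delta\|\colon \Delta\in\cE,\ \det(I-W\Delta)=0\}\big)^{-1},
$$
taken to be $0$ if there is no such $\Delta$. We refer to \cite{PD,DP} for its role in Robust Control Theory. Write $\bD$ for the unit disk, $\bT$ for the unit circle, and $RH^\infty$ for the matrices of real rational functions without poles in $\overline\bD$. Two problems go under the name of {\em $\mu$-synthesis} (see \cite{Young}).
\begin{enumerate}
\item[(NP)] The {\em structured Nevanlinna--Pick problem}. Given distinct points $z_j\in\bD$ and matrices $W_j$ ($1\le j\le k$), decide whether there is a holomorphic matrix function $F$ on $\bD$ with $F(z_j)=W_j$ for all $j$ and $\mu_\cE(F(z))\le1$ for all $z\in\bD$.
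\item[(MM)] The {\em structured model-matching problem}. Given $T_1,T_2,T_3\in RH^\infty$, decide whether the optimal value
\begin{equation}\label{gamma}
\gamma_\cE(T_1,T_2,T_3)=\inf_{Q\in RH^\infty}\ \sup_{z\in\bT}\ \mu_\cE\big(T_1(z)-T_2(z)Q(z)T_3(z)\big)
\end{equation}
is less than $1$.
\end{enumerate}
The first is the form usually studied in operator theory. The second is the form in which one meets the question of whether a plant has a robustly stabilizing controller.

The model case is $\cE=\bC^{N\times N}$, where $\mu_\cE$ is the operator norm and dilation theory solves both problems. In particular, by Sarason's approach \cite{Sarason} and the commutant lifting theorem, (NP) is solvable exactly when a certain matrix built from the data is a contraction, that is, has $\overline\bD$ as a spectral set.

Agler and Young \cite{AY99} began a program to carry this method over to other structures. For the scalar $2\times2$ matrices one is led to the symmetrized bidisk, for the diagonal $2\times2$ matrices to the tetrablock \cite{AWY}, and for the two unital algebras of triangular $2\times 2$ matrices which contain a nonzero nilpotent to the pentablock \cite{ALY} and the hexablock (see \cite{PT}). One then studies the commuting tuples having such a domain as a spectral set. For the tetrablock, conditional dilations were constructed by Bhattacharyya \cite{Bhat}, and functional models and complete unitary invariants by Ball and Sau \cite{BS}. Very recently Mandal and Ray \cite{MR} showed that rational dilation fails on the tetrablock, and Pal and Tomar \cite{PT} did the same for the pentablock and the hexablock.

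The failure of rational dilation does not by itself exclude a Pick-type theorem. Indeed, interpolation into the closed symmetrized bidisk or the closed tetrablock is equivalent to the solvability of a finite system of matrix inequalities and rank conditions \cite{AY04,BLY}. Likewise, when $\cE=\bC I$, so that $\mu_\cE$ is the spectral radius, Bercovici, Foias and Tannenbaum \cite{BFT} reduced the strict form of (NP) to Pick's condition for matrices similar to the $W_j$. Such criteria are not convex, but they are decidable by Tarski's theorem \cite{Tarski}. The question behind the whole program is whether $\mu$-synthesis has a solvability criterion in general.

In this paper we show that it does not. Let $S$ be any recursively enumerable set of positive integers, for instance the halting set. We construct three sequences of problems, indexed by $m=1,2,\dots$. Their data have rational coefficients, depend rationally on $m$, and have sizes and degrees independent of $m$.
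\begin{enumerate}
\item[(i)] {\em For a fixed commutative unital algebra $\cE$ of upper triangular matrices, the $m$-th problem of type {\rm (NP)}, which has only the nodes $0$ and $1/2$, is solvable if and only if $m\in S$} (Theorem \ref{T:NP}).
\item[(ii)] {\em For $\cE=\bC I$, the $m$-th problem of type {\rm (MM)} has optimal value $0$ if $m\in S$, and at least $1$ if $m\notin S$} (Theorem \ref{T:MM}).
\item[(iii)] {\em The $m$-th finite family of linear systems has a common stabilizing controller if and only if $m\in S$} (Theorem \ref{T:SS}).
\end{enumerate}
Thus there is no general Schwarz lemma for $\mu$, and the optimal value \eqref{gamma} cannot even be approximated by an algorithm. Moreover, no effective criterion in terms of spectral sets or normal dilations can be necessary and sufficient, whatever domain one uses (Corollary \ref{C:none}).

Let us compare this with earlier negative results. The evaluation of $\mu_\cE$ is NP-hard when the size and the number of blocks grow \cite{BYDM,TO}. That difficulty is absent in (ii), where $\mu_\cE$ is the spectral radius of a matrix of fixed size. Blondel and Gevers \cite{BG} proved that simultaneous stabilizability of three scalar systems is not a semialgebraic condition; this excludes criteria of one particular form, but not algorithms. The undecidability results surveyed in \cite{BT} concern time-varying, nonlinear or stochastic problems. As far as we know, decidability was open for each of the three linear time-invariant problems above.

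All three results rest on one fact of function theory (Theorem \ref{T:core}): one cannot decide whether holomorphic functions can be substituted into a given polynomial so that the result has no zeros in the disk. The idea is as follows. Consider two functions which omit $0$ and $1$ and are very small at the origin. Algebraic relations between them at two points force near equality in Harnack's inequality, so that they are close to constant multiples of singular inner functions with one atom each. A relation at a third point then forces the mass of the atom to be close to a lattice, and a derivative at the origin makes this mass available for arithmetic. The use of the theorems of Schottky and Landau in stabilization problems goes back to Blondel and his collaborators (see \cite{Blondel}). Replacing integers by approximate zeros of a periodic function is the idea of Richardson \cite{Richardson}, and encoding quadratic problems in $\mu$ is the idea of \cite{BYDM}.

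The remaining sections are arranged as follows. Section \ref{S:core} proves the theorem on zero-free functions. Section \ref{S:NP} applies it to (NP). Section \ref{S:MM} applies it to (MM) and collects the consequences for solvability criteria. Section \ref{S:SS} treats simultaneous stabilization.

\section{Diophantine sets and zero-free functions on the disk}\label{S:core}

Throughout the paper $S$ is a fixed recursively enumerable set of positive integers, and $m$ is a positive integer. We write $\bD_{1/2}=\{|z|<1/2\}$. We let $\cA$ denote the algebra of functions which are holomorphic near $\overline\bD$ and real on the real axis.

\subsection{Classical tools}
We shall use the following three facts.
\begin{enumerate}
\item[(F1)] (Davis, Putnam, Robinson, Matiyasevich; see \cite{Davis}.) There is a polynomial $\Pi$ with integer coefficients such that $m\in S$ if and only if $\Pi(m,n_1,\dots,n_\ell)=0$ for some $n_1,\dots,n_\ell\in\bZ$.
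\item[(F2)] (Schottky.) The holomorphic functions on a disk which omit $0$ and $1$ and take the value $2$ at a given point are uniformly bounded on each compact subset. Hence their derivatives at that point are uniformly bounded.
\item[(F3)] (The modular function; see \cite{Ahlfors}.) There is a holomorphic function $L(\xi)=16\xi+O(\xi^2)$ on $\bD$, with real Taylor coefficients, such that $g\mapsto L(e^{-g})$ is a covering map from the right half-plane onto $\bC\setminus\{0,1\}$.
\end{enumerate}

\subsection{Inequalities at a point}
Put
$$
\nu_0(z)=z,\qquad \nu_1(z)=3z-1,\qquad \nu_2(z)=5z^2-2z+1 .
$$
The zeros of these polynomials are $0$, $1/3$ and $z_\pm=(1\pm2i)/5$. They lie in $\bD_{1/2}$, and the map
$$
s(z)=\frac{1+z}{1-z}
$$
takes them to $1$, $2$ and $1\pm i$. The next lemma expresses an inequality at these points by means of omitted values.

\begin{lemma}\label{L:test}
There is a positive integer $\kappa$ such that, for $\nu\in\{\nu_0,\nu_1,\nu_2\}$, the expression
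$$
H_\nu(\psi,g)=2+\nu\cdot(\psi^\kappa+\nu g)
$$
has the following properties.
\begin{enumerate}
\item If $\psi,g$ are holomorphic on $\bD_{1/2}$ and $H_\nu(\psi,g)$ omits $0$ and $1$ there, then $|\psi|\le2$ at the zeros of $\nu$.
\item If $\psi\in\cA$ and $|\psi|\le1/2$ at the zeros of $\nu$, then there is $g\in\cA$ such that $H_\nu(\psi,g)$ omits $0$ and $1$ on $\overline\bD$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a zero $a$ of $\nu$, the function $H_\nu(\psi,g)$ has value $2$ and derivative $\nu'(a)\psi(a)^\kappa$. By (F2), $|\psi(a)|^\kappa$ is bounded by an absolute constant. This gives (1) for large $\kappa$.

For (2), let $p$ be the real polynomial of degree less than $\deg\nu$ which agrees with $\psi^\kappa$ at the zeros of $\nu$, and put $g=(p-\psi^\kappa)/\nu$. Then $H_\nu(\psi,g)=2+\nu p$, and $|\nu p|\le C2^{-\kappa}<1$ on $\overline\bD$ for large $\kappa$.
\end{proof}

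\subsection{Recognizing the integers}
Set $\omega=8\pi/3$. With functions $u,v,w$ of $z$ we associate
\begin{equation}\label{psi}
\begin{gathered}
\psi_0=\frac1u\Big(\frac{16^3v}{u^4}-1-zw\Big),\\
\psi_1=\frac1u\Big(\frac vu-1\Big)^4,\qquad
\psi_2=\frac1u\Big(\frac{16^3v^3}{u^6}-1\Big)^4 .
\end{gathered}
\end{equation}

\begin{proposition}\label{P:integers}
{\rm (1)} There are constants $\varepsilon_0,\beta\in(0,1)$ with the following property. Let $u,v,w$ be holomorphic on $\bD$, and suppose that
\begin{enumerate}
\item[(a)] $u$ and $v$ omit $0$ and $1$ on $\bD$, and $|u(0)|\le\varepsilon_0$;
\item[(b)] $2+z\psi_0$ omits $0$ and $1$ on $\bD_{1/2}$;
\item[(c)] $|\psi_1(1/3)|\le2$ and $|\psi_2(z_+)|\le2$.
\end{enumerate}
Then $\operatorname{dist}(w(0),\omega\bZ)\le|u(0)|^\beta$.

\smallskip\noindent
{\rm (2)} For every large integer $k$ there are $u,v,w\in\cA$ such that $u$ and $v$ omit $0$ and $1$ on $\overline\bD$, $\psi_0\equiv0$, and the numbers
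$$
u(0),\quad w(0)-\omega k,\quad \psi_1(1/3),\quad \psi_2(z_\pm)
$$
are all $O(e^{-k/2})$.
\end{proposition}

\begin{proof}
We begin with statement (1). All implied constants are absolute, and $\varepsilon_0$ is taken small. By (F3) we can write $u=L(e^{-g})$ with $g$ holomorphic and $\re g>0$ on $\bD$. We choose the lift for which $e^{-g(0)}$ is the solution near $0$ of $L(\xi)=u(0)$. Then $t:=\re g(0)$ is large and $|u(0)|$ is comparable to $e^{-t}$. Let us write $a\approx b$ if $a-b=O(e^{-ct})$ for some absolute $c>0$.

By (b), (F2) and the maximum principle, $\psi_0=O(1)$ for $|z|\le1/4$. Hence $v(0)=16^{-3}u(0)^4(1+O(e^{-t}))$, and we can write $v=L(e^{-h})$ with $\re h>0$ and $\re h(0)=4t+O(1)$. Harnack's inequality gives $\re g\ge t/3$ and $\re h\ge t/3$ for $|z|\le1/2$. On that disk, therefore,
\begin{equation}\label{uv}
u=16e^{-g}\big(1+O(e^{-t/3})\big),\qquad v=16e^{-h}\big(1+O(e^{-t/3})\big),
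\end{equation}
and in particular $u\approx0$. The bounds on $\psi_0,\psi_1,\psi_2$ now give
\begin{equation}\label{three}
e^{4g(0)-h(0)}\approx1,\qquad e^{g(1/3)-h(1/3)}\approx1,\qquad e^{6g(z_+)-3h(z_+)}\approx1 .
\end{equation}
Consider $\Phi=16^3v/u^4=1+zw+u\psi_0$. By Cauchy's estimate, $\Phi(0)\approx1$ and $\Phi'(0)\approx w(0)$. By \eqref{uv} and Cauchy's estimate, $\Phi'(0)/\Phi(0)\approx4g'(0)-h'(0)$. The last quantity is $O(t)$, because $g$ and $h$ have positive real part. Thus
\begin{equation}\label{w0}
w(0)\approx4g'(0)-h'(0).
\end{equation}

We next use the Herglotz representations
$$
g(z)=i\theta+\int_\bT\frac{\zeta+z}{\zeta-z}\,d\sigma_g(\zeta),\qquad
h(z)=i\theta'+\int_\bT\frac{\zeta+z}{\zeta-z}\,d\sigma_h(\zeta),
$$
where $\theta,\theta'$ are real, $\sigma_g(\bT)=t$ and, by \eqref{three}, $\sigma_h(\bT)\approx4t$. The Poisson kernel at $1/3$ is $P(\zeta)=4/(5-3\re\zeta)$, and
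$$
2-P(\zeta)\ge\tfrac38|\zeta-1|^2,\qquad P(\zeta)-\tfrac12\ge\tfrac3{32}|\zeta+1|^2 .
$$
Taking moduli in the first two relations of \eqref{three}, we find
\begin{align*}
&\int(2-P)\,d\sigma_g+\int(P-\tfrac12)\,d\sigma_h\\
&\qquad=\tfrac12\re\big(4g(0)-h(0)\big)-\re\big(g(1/3)-h(1/3)\big)\approx0 .
\end{align*}
Both masses are $O(t)$, so the Cauchy--Schwarz inequality gives $\int|\zeta-1|\,d\sigma_g\approx0$ and $\int|\zeta+1|\,d\sigma_h\approx0$. Consequently, uniformly for $|z|\le1/2$,
\begin{equation}\label{rigid}
g\approx i\theta+ts,\qquad h\approx i\theta'+4t/s .
\end{equation}

Substitute \eqref{rigid} into \eqref{three}. It follows that each of the numbers
$$
4\theta-\theta',\qquad \theta-\theta',\qquad 6\theta-3\theta'+12t
$$
is $\approx0$ modulo $2\pi$. Subtracting the first and twice the second from the third, we see that $12t\approx0$ modulo $2\pi$. On the other hand, \eqref{rigid} and Cauchy's estimate give $g'(0)\approx2t$ and $h'(0)\approx-8t$. Hence $w(0)\approx16t$ by \eqref{w0}, and $\operatorname{dist}(w(0),\omega\bZ)\approx0$. This proves (1) for suitable $\beta$ and $\varepsilon_0$.

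\smallskip
For statement (2), let $t=\pi k/6$. Choose the real number $t'=4t+O(e^{-t})$ for which $L(e^{-t'})=16^{-3}L(e^{-t})^4$. For $0<\rho\le1$ put
$$
u(z)=L\big(e^{-ts(\rho z)}\big),\qquad v(z)=L\big(e^{-t'/s(\rho z)}\big),\qquad w=\frac1z\Big(\frac{16^3v}{u^4}-1\Big).
$$
The choice of $t'$ makes $w$ holomorphic, and $\psi_0\equiv0$. For $\rho=1$ we have $u(0)=O(e^{-t})$ and
$$
w(0)=\frac{v'(0)}{v(0)}-4\frac{u'(0)}{u(0)}=16t+O(te^{-t})=\omega k+O(te^{-t}).
$$
At $1/3$ we have $|u|\sim16e^{-2t}$ and $v/u=1+O(e^{-t})$. At $z_\pm$ we have $|u|\sim16e^{-t}$ and
$$
16^3v^3/u^6=e^{\pm12it}(1+O(e^{-t}))=1+O(e^{-t}).
$$
Since $\pi/6>1/2$, the required estimates hold for $\rho=1$. By continuity they hold for some $\rho<1$ depending on $k$. For this $\rho$ the three functions belong to $\cA$, and $u,v$ omit $0$ and $1$ on $\overline\bD$.
\end{proof}

\subsection{A polynomial which encodes $S$}
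We can now prove the result on which the rest of the paper depends.

\begin{thm}\label{T:core}
There are a polynomial $f(m,z,q)$ with integer coefficients, where $q=(q_1,\dots,q_n)$, and a set $J\subset\{1,\dots,n\}$ with the following properties.
\begin{enumerate}
\item At every point where $f\ne0$ we have $q_i\notin\{0,1\}$ for all $i\in J$.
\item If $m\in S$, there are $q_1,\dots,q_n\in\bQ[z]$ such that $f(m,z,q(z))$ has no zero in $\overline\bD$.
\item Suppose that $q\colon\bD\to\bC^n$ is holomorphic, that $q_i$ omits $0$ and $1$ on $\bD$ for all $i\in J$, and that $f(m,z,q(z))$ has no zero in $\bD_{1/2}$. Then $m\in S$.
\end{enumerate}
In particular, $m\in S$ if and only if $f(m,z,q(z))$ is zero-free on $\bD$ for some holomorphic $q$.
\end{thm}

\begin{proof}
Let $\Pi$ be as in (F1). Choose $e\ge1$ so that
$$
\widetilde\Pi(m,n_1,\dots,n_{\ell+1})=n_{\ell+1}^e\,\Pi(m,n_1/n_{\ell+1},\dots,n_\ell/n_{\ell+1})
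$$
is a polynomial. Introduce variables $u_j,v_j,w_j$ for $0\le j\le\ell+1$, and let $\psi_{0,j},\psi_{1,j},\psi_{2,j}$ be the corresponding expressions \eqref{psi}. Let $K$ be a large integer, depending only on $\widetilde\Pi$, to be fixed below. By a \textbf{test} we mean any of the following pairs $(\nu,\psi)$, where $0\le i,j\le\ell+1$:
\begin{gather}
(\nu_1,\psi_{1,j}),\qquad(\nu_2,\psi_{2,j}),\label{testA}\\
(\nu_0,Km^Ku_j),\qquad(\nu_0,Kw_i^Ku_j),\label{testB}\\
(\nu_0,w_{\ell+1}-w_0-8),\qquad\big(\nu_0,\widetilde\Pi(m,w_1-w_0,\dots,w_{\ell+1}-w_0)\big).\label{testC}
\end{gather}
Introduce one further variable $g$ for each test. Let $q$ consist of these variables and of all the $u_j,v_j,w_j$, and let $J$ index the $u_j$ and the $v_j$. Form the finite list
\begin{equation}\label{list}
u_j,\quad v_j,\quad 2+z\psi_{0,j},\quad H_\nu(\psi,g)\ \text{ for each test }(\nu,\psi).
\end{equation}
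Its members are polynomials over $\bZ$ in $m$, $z$, $q$ and the $u_j^{-1}$. Put
$$
f=\Big(\prod_ju_j\Big)^{M}\prod_{h}h(h-1),
$$
where $h$ runs through \eqref{list} and $M$ is strictly larger than is needed to clear the denominators. Then $f\ne0$ exactly when every $u_j$ is nonzero and no member of \eqref{list} equals $0$ or $1$. This gives (1).

Suppose that $\Pi(m,n_1,\dots,n_\ell)=0$. Apply Proposition \ref{P:integers}(2) with the integers
$$
k_0=k,\qquad k_j=k+n_j\quad(1\le j\le\ell),\qquad k_{\ell+1}=k+1
$$
to obtain $u_j,v_j,w_j\in\cA$, and let $k\to\infty$. For the first test in \eqref{testC}, $\psi(0)$ tends to $\omega-8=0.377\ldots$. For all the other tests, the values of $\psi$ at the zeros of $\nu$ tend to $0$. For large $k$, Lemma \ref{L:test}(2) therefore supplies the remaining variables, and we obtain $q\in\cA^n$ with $f(m,z,q(z))\ne0$ on $\overline\bD$. Uniform approximation by polynomials with rational coefficients gives (2).

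Finally, let $q$ be as in (3). By Lemma \ref{L:test}(1), $|\psi|\le2$ at the zeros of $\nu$ for every test. Put $\varepsilon=\max_j|u_j(0)|$ and $B=\max\{m,\max_j|w_j(0)|\}$. The tests \eqref{testB} give $\varepsilon B^K\le2/K$. Take $K$ so large that $2/K\le\varepsilon_0$. Then \eqref{testA} and Proposition \ref{P:integers}(1) yield integers $k_j$ with
$$
|w_j(0)-\omega k_j|\le\varepsilon^\beta\le(2/K)^\beta B^{-K\beta}\le1 .
$$
The first test in \eqref{testC} gives $|\omega(k_{\ell+1}-k_0)-8|\le4$, so $k_{\ell+1}-k_0=1$. Put $n_j=k_j-k_0$, and let $E$ be the total degree of $\widetilde\Pi$. The value at $0$ of the second test in \eqref{testC} differs from $\omega^e\Pi(m,n_1,\dots,n_\ell)$ by at most $CB^E\varepsilon^\beta$, where $C$ depends only on $\widetilde\Pi$. We fix $K$ so that also $K\beta\ge E$ and $C(2/K)^\beta\le1$. Then
$$
\omega^e\,|\Pi(m,n_1,\dots,n_\ell)|\le3<\omega .
$$
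The integer $\Pi(m,n_1,\dots,n_\ell)$ must therefore vanish, and $m\in S$.
\end{proof}

\begin{remark}
Applied to the equation $q_0f(m,z,q)=1$, the theorem shows that Hilbert's tenth problem, with coefficients in $\bZ[z]$, has a negative solution in every ring between the scalar functions in $RH^\infty$ and the ring of all holomorphic functions on $\bD$. See \cite{PZ} for background on decision problems in rings of analytic functions.
\end{remark}

\section{The two-point structured Nevanlinna--Pick problem}\label{S:NP}

In this section and the next we convert polynomial equations into bilinear ones, using the following notation. Given a tuple $t$ of variables and a degree bound, we consider vectors $x=(x_\alpha)$ indexed by the monomials $t^\alpha$ within that bound. We write $x_0$ for the coordinate belonging to the monomial $1$, and $x_i$ for the one belonging to $t_i$. We put $[t]=(t^\alpha)$. For a polynomial $G=\sum G_\alpha t^\alpha$ we put $G[x]=\sum G_\alpha x_\alpha$, so that $G[x]=G(t)$ when $x=[t]$. The \textbf{binomial forms} are the bilinear forms
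\begin{equation}\label{binomial}
y_\alpha x_\beta-y_{\alpha'}x_{\beta'},\qquad \alpha+\beta=\alpha'+\beta' .
\end{equation}
They vanish whenever $x$ and $y$ are multiples of the same vector $[t]$.

\subsection{The algebra}
Let $f$ be as in Theorem \ref{T:core}, let $d$ be its degree in $q$, and put $c(z)=z(2z-1)$. In the variables $t=(t_1,t_2,t_3,p_0,p)$, where $p=(p_1,\dots,p_n)$, consider the polynomials
$$
G_1=t_1^2t_3-2t_2,\qquad G_2=p_0\,c(t_3)^d f\big(t_1,t_3,p/c(t_3)\big)-c(t_3)^{d+1}.
$$
Take the larger of their degrees as the degree bound, and let $\cX$ be the Euclidean space of the vectors $x$. Let $\cY=\bC\oplus\cX$, with elements $Y=(y_*,y)$. We identify a matrix $P\colon\cX\to\cY$ with the bilinear form $Y^{\top}Px$.

Let $\cP_0$ be the span of the forms $y_*x_0$, $y_*x_1$, $y_*x_2$. Let $\cP_1$ be the span of the binomial forms together with $y_0G_1[x]$ and $y_0G_2[x]$, and let $\cP=\cP_0+\cP_1$. Matrices $P_0\in\cP_0$ and $P_1\in\cP_1$ occupy different rows, so
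\begin{equation}\label{rows}
\|P_0\|^2\le\|P_0+P_1\|^2\le\|P_0\|^2+\|P_1\|^2 .
\end{equation}
On $\bC\oplus\cY\oplus\cX$ define
\begin{equation}\label{algebra}
\cE=\left\{\begin{bmatrix}\sigma&0&0\\0&\tau I&P\\0&0&\tau I\end{bmatrix}\colon\sigma,\tau\in\bC,\ P\in\cP\right\},\qquad
W(Y,x)=\begin{bmatrix}0&Y^\top&0\\0&0&0\\x&0&0\end{bmatrix}.
\end{equation}
Then $\cE$ is a commutative unital algebra. Its diagonal part is of the tetrablock type, and its lower right corner is of the pentablock type.

\begin{lemma}\label{L:mu}
{\rm (1)} Let $W$ be any matrix on $\bC\oplus\cY\oplus\cX$ whose $(1,2)$ block is $Y^\top$ and whose $(3,1)$ block is $x$. If $\mu_\cE(W)\le1$, then $|Y^\top Px|\le\|P\|$ for all $P\in\cP$.

\smallskip\noindent
{\rm (2)} If all the forms in $\cP_1$ vanish at $(y,x)$, then
$$
\mu_\cE(W(Y,x))^2=|y_*|\,\|(x_0,x_1,x_2)\| .
$$
\end{lemma}

\begin{proof}
Write $W=\sbm{a&B\\C&D}$ relative to $\bC\oplus(\cY\oplus\cX)$. Let $\|P\|=1$, $\Delta=\sbm{0&P\\0&0}$ and $\lambda\in\bD$. By hypothesis $I-W(\sigma\oplus\lambda\Delta)$ is invertible for all $\sigma\in\bD$. Taking $\sigma=0$ shows that $I-\lambda D\Delta$ is invertible. Taking a Schur complement then shows that
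$$
a+\lambda B\Delta(I-\lambda D\Delta)^{-1}C
$$
has modulus at most $1$. The derivative of this function at $\lambda=0$ is $Y^\top Px$, so (1) follows from Cauchy's estimate.

For the element $\Delta$ of $\cE$ displayed in \eqref{algebra} we have
$$
\det(I-W(Y,x)\Delta)=1-\sigma Y^\top Px .
$$
Also $\|\Delta\|\ge\max\{|\sigma|,\|P\|\}$, with equality if $\tau=0$. Hence $\mu_\cE(W(Y,x))^2$ is the supremum of $|Y^\top Px|$ over the unit ball of $\cP$. Statement (2) now follows from the first inequality in \eqref{rows}.
\end{proof}

We also need the uniqueness of complex geodesics in the Euclidean ball, in the following special case.

\begin{lemma}\label{L:ball}
Let $a,b$ be orthogonal vectors with $\|a\|^2+\|b\|^2=1$ and $b\ne0$. If $U$ is holomorphic on $\bD$, $\|U\|\le1$, and $U(z)=a+zb$ for $z=0$ and $z=1/2$, then $U(z)=a+zb$ for all $z$.
\end{lemma}

\begin{proof}
Since $a+\zeta b$ is a unit vector for each $\zeta\in\bT$, we have $|\langle U,b\rangle|\le1-\re\langle U,a\rangle$. Thus $h=\langle U,b\rangle/(1-\langle U,a\rangle)$ is holomorphic and bounded by $1$. It fixes $0$ and $1/2$, so $h(z)=z$. For the boundary values of $U$ this says that $\langle U(\zeta),a+\zeta b\rangle=1$ almost everywhere. Hence $U(\zeta)=a+\zeta b$ almost everywhere.
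\end{proof}

\subsection{The interpolation data}
For $z\in\{0,1/2\}$ define $W_m(z)=W(Y,x)$, where
\begin{equation}\label{data}
y_*=\frac2{m^2+2},\qquad x=y=[t],\qquad t=(m,\ m^2z/2,\ z,\ 0,\ 0).
\end{equation}
Both $G_1$ and $G_2$ vanish at this $t$, because $c(z)=0$. Observe that
\begin{equation}\label{geodesic}
\frac{2}{m^2+2}\Big(1,\,m,\,\frac{m^2z}2\Big)=a+zb,\qquad a=\frac{(2,2m,0)}{m^2+2},\quad b=\frac{(0,0,m^2)}{m^2+2},
\end{equation}
and that $a,b$ are as in Lemma \ref{L:ball}. In particular, Lemma \ref{L:mu}(2) shows that both target matrices satisfy $\mu_\cE(W_m(z))<1$.

\begin{thm}\label{T:NP}
Let $\cE$ be the algebra \eqref{algebra}. The following are equivalent:
\begin{enumerate}
\item[(i)] $m\in S$;
\item[(ii)] there is $F\in RH^\infty$ with $F(0)=W_m(0)$, $F(1/2)=W_m(1/2)$ and $\mu_\cE(F(z))<1$ for all $z\in\bD$;
\item[(iii)] there is a holomorphic $F$ on $\bD$ with $F(0)=W_m(0)$, $F(1/2)=W_m(1/2)$ and $\mu_\cE(F(z))\le1$ for all $z\in\bD$.
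\end{enumerate}
Hence, if $S$ is not recursive, the two-point problem {\rm (NP)} for $\cE$ is undecidable.
\end{thm}

\begin{proof}
Assume (i), and let $q$ be as in Theorem \ref{T:core}(2). Put
$$
t(z)=\Big(m,\ \frac{m^2z}2,\ z,\ \frac{c(z)}{f(m,z,q(z))},\ c(z)q(z)\Big),
$$
and let $F=W(Y,x)$ with $x=y=[t(z)]$ and $y_*=2/(m^2+2)$. Then $F\in RH^\infty$, and $F$ takes the required values. Since $G_1(t(z))=G_2(t(z))=0$, Lemma \ref{L:mu}(2) gives $\mu_\cE(F(z))^2=\|a+zb\|<1$ on $\bD$. Thus (i) implies (ii), which plainly implies (iii).

Assume (iii), and let $Y(z)^\top$ and $x(z)$ be the $(1,2)$ and $(3,1)$ blocks of $F(z)$. Fix $P_1\in\cP_1$ of norm $1$. By Lemma \ref{L:mu}(1) and the second inequality in \eqref{rows}, the function
$$
U=\big(y_*x_0,\ y_*x_1,\ y_*x_2,\ Y^\top P_1x\big)
$$
takes values in the closed unit ball of $\bC^4$. It equals $(a+zb,0)$ at the two nodes, hence everywhere by Lemma \ref{L:ball}. Therefore $x_0$ has no zeros,
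$$
x_1/x_0=m,\qquad x_2/x_0=m^2z/2,
$$
and every form in $\cP_1$ vanishes identically at $(y(z),x(z))$.

Put $\xi=x/x_0$. The binomial forms give first $y_\alpha=y_0\xi_\alpha$, and then $y_0\xi_{\alpha+\beta}=y_0\xi_\alpha\xi_\beta$ whenever $\alpha+\beta$ is within the degree bound. As $y_0(0)=1$, we may cancel the holomorphic function $y_0$. Thus $\xi=[t]$ for a holomorphic function $t=(m,m^2z/2,t_3,p_0,p)$. In the same way the last two forms give $G_1(t)=G_2(t)=0$.

The equation $G_1(t)=0$ says that $t_3=z$. By \eqref{data}, $p_0$ and $p$ vanish at both zeros of $c$, so $q_0=p_0/c$ and $q=p/c$ are holomorphic on $\bD$. The equation $G_2(t)=0$ becomes $q_0f(m,z,q)=1$. Hence $m\in S$ by Theorem \ref{T:core}.
\end{proof}

\section{Model matching for the spectral radius}\label{S:MM}

The proof of Theorem \ref{T:NP} uses extremal data to force exact identities. In this section we use only approximate identities. This allows us to treat the simplest structure $\cE=\bC I$ and to produce a gap in the optimal value. We write $r(W)$ for the spectral radius of $W$.

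The vectors $x,y$ are now indexed by the monomials of degree at most $d$ in $q=(q_1,\dots,q_n)$. We call a polynomial $\varphi=\sum\varphi_\alpha q^\alpha$ of degree at most $d$ \textbf{normalized} if $\sum|\varphi_\alpha|\le1$.

\subsection{Approximate solutions of the binomial equations}

\begin{lemma}\label{L:approx}
There is $\eta\in(0,1)$, depending only on $n$ and $d$, with the following property. Suppose that $\varphi$ is normalized, that every binomial form has modulus at most $\eta$ at $(y,x)$, and that $|y_0\varphi[x]-1|\le\eta$. Then
\begin{equation}\label{conclusion}
x_0\ne0\quad\text{and}\quad\varphi(x_1/x_0,\dots,x_n/x_0)\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
We use the maximum norm and assume $\eta\le1/4$. Clearly $x\neq0$. After rescaling $x$ and $y$ by reciprocal factors, we may assume that $\|x\|=|x_\gamma|=1$ for some index $\gamma$. With $b=y_\gamma/x_\gamma$ we have $\|y-bx\|\le\eta$. Hence $|bx_0\varphi[x]-1|\le2\eta$, and
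$$
|b|\,|x_\alpha x_\beta-x_{\alpha'}x_{\beta'}|\le3\eta\qquad(\alpha+\beta=\alpha'+\beta').
$$
It follows that $x_0\varphi[x]\ne0$ and that
\begin{equation}\label{quadrics}
|x_\alpha x_\beta-x_{\alpha'}x_{\beta'}|\le6\eta\,|x_0\varphi[x]| .
\end{equation}

The quadrics in \eqref{quadrics} generate the ideal of the cone $\cV$ over the Veronese variety, and $\cV$ is smooth away from the origin (see \cite{Harris}). By the implicit function theorem and compactness, the distance from a unit vector to $\cV$ is at most a constant $C=C(n,d)$ times the largest modulus of these quadrics at that vector. So there is $x'\in\cV$ with
$$
\|x-x'\|\le\theta\,|x_0\varphi[x]|,\qquad\theta=6C\eta .
$$
Take $\theta\le1/2$. Since $|x_0|\le1$ and $|\varphi[x]|\le1$, we have $x_0'\ne0$, $|\varphi[x']|\ge|\varphi[x]|/2$ and $\|x'\|\le2$. Thus $x'=x_0'[q']$ for some $q'\in\bC^n$. With $\rho=\max\{1,\|q'\|\}$ we have $|x'_0|\rho^d=\|x'\|\le2$, and so
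$$
|\varphi(q')|=|\varphi[x']|/|x'_0|\ge\tfrac14\rho^d|\varphi[x]| .
$$

Now let $q_i=x_i/x_0$. Since $x_0(q_i-q_i')=(x_i-x_i')-q_i'(x_0-x_0')$, we have $\|q-q'\|\le2\theta\rho|\varphi[x]|\le\rho$. Therefore
$$
|\varphi(q)-\varphi(q')|\le d(2\rho)^{d-1}\|q-q'\|\le d\,2^d\theta\rho^d|\varphi[x]| .
$$
Consequently $\varphi(q)\ne0$ as soon as $d\,2^d\theta<1/4$.
\end{proof}

\subsection{Passage to a characteristic polynomial}
Let $P_1,\dots,P_K$ be the matrices of the binomial forms. Let $P_0$ be the matrix of the form $y_0\varphi[x]$; it depends linearly on $\varphi$. Put
$$
n_k=3(K+1+k)\quad(0\le k\le K),\qquad P(\lambda)=\sum_{k=0}^K\lambda^{n_k}P_k,
$$
and
\begin{equation}\label{DN}
\bfD(\lambda)=\begin{bmatrix}1+\lambda^{n_0+2}&0\\0&I\end{bmatrix},\qquad
\bfN_\varphi(\lambda)=\begin{bmatrix}\lambda^2&0\\0&P(\lambda)\end{bmatrix}.
\end{equation}
For an arbitrary matrix $Q=\sbm{a&y^\top\\x&X}$ of the same size we set
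$$
\chi_{\varphi,Q}(\lambda)=\det\big(\bfD(\lambda)-Q\bfN_\varphi(\lambda)\big)=1+\sum_{i\ge1}c_i\lambda^i .
$$

\begin{proposition}\label{P:char}
{\rm (1)} If $\varphi$ is normalized and $|c_i|\le\eta/2$ for all $i\ge1$, then \eqref{conclusion} holds.

\smallskip\noindent
{\rm (2)} If $\varphi(q)\ne0$, and if $a=0$, $X=0$, $x=[q]$ and $y=[q]/\varphi(q)$, then $\chi_{\varphi,Q}\equiv1$.

\smallskip\noindent
{\rm (3)} There are an $N\times N$ matrix $A(\varphi)$, affine in $\varphi$ with integer coefficients, and a constant isometry $T_2$ and coisometry $T_3$ with entries $0$ and $1$, such that
$$
\chi_{\varphi,Q}(\lambda)=\det\big(I-\lambda(A(\varphi)+T_2QT_3)\big)\quad\text{for all }\varphi,\ Q,\ \lambda .
$$
\end{proposition}

\begin{proof}
Writing $P=P(\lambda)$, we have
\begin{equation}\label{expand}
\chi_{\varphi,Q}=(1+\lambda^{n_0+2}-a\lambda^2)\det(I-XP)-\lambda^2y^\top P\operatorname{adj}(I-XP)\,x .
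\end{equation}
Any term containing two of the factors $\lambda^{n_k}$ has degree at least $2n_0>n_K+2$. The exponents $2$, $n_k$ and $n_k+2$ are pairwise distinct. Hence
$$
c_2=-a,\qquad c_{n_k}=-\tr(XP_k),\qquad c_{n_k+2}=\delta_{k0}+c_2c_{n_k}-y^\top P_kx .
$$
Under the hypothesis of (1) we obtain $|y^\top P_kx-\delta_{k0}|\le\eta/2+\eta^2/4\le\eta$, and Lemma \ref{L:approx} applies. Under the hypothesis of (2) we have $y^\top Px=\lambda^{n_0}$, and \eqref{expand} reduces to $1$.

For (3), define matrices $A_1,\dots,A_M$ by
$$
\sum_{i=1}^M\lambda^iA_i=\begin{bmatrix}I-\bfD(\lambda)&0\\\lambda^{-1}\bfN_\varphi(\lambda)&0\end{bmatrix},
$$
which is possible because the right side is a polynomial vanishing at $0$. Put $\widehat Q=\sbm{0&Q\\0&0}$. A Schur complement gives
$$
\chi_{\varphi,Q}(\lambda)=\det\Big(I-\lambda\widehat Q-\sum_i\lambda^iA_i\Big).
$$
This equals $\det(I-\lambda F)$ for the block companion matrix
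$$
F=\begin{bmatrix}A_1+\widehat Q&A_2&\cdots&A_M\\I&0&\cdots&0\\&\ddots&\ddots&\vdots\\0&&I&0\end{bmatrix},
$$
which has the required form.
\end{proof}

Choose positive integers $C_0$ and $e_0$ such that
\begin{equation}\label{phimz}
\varphi_{m,z}(q)=\frac{f(m,z,q)}{C_0m^{e_0}}
\end{equation}
is normalized for all $m\ge1$ and $z\in\overline\bD$. Choose an integer $R\ge2^{N+1}/\eta$, and put
$$
T_{1,m}(z)=R\,A(\varphi_{m,z}).
$$
This is a matrix polynomial in $z$ with rational coefficients. Its size is fixed, and its degree is bounded independently of $m$.

\begin{thm}\label{T:MM}
{\rm (1)} If $m\in S$, there is $Q\in RH^\infty$ such that $T_{1,m}(z)-T_2Q(z)T_3$ is nilpotent for every $z\in\overline\bD$.

\smallskip\noindent
{\rm (2)} If $m\notin S$, then for every holomorphic $Q$ on $\bD$ there is $z\in\bD$ with $r(T_{1,m}(z)-T_2Q(z)T_3)>1$. If $Q\in RH^\infty$, there is also such a point on $\bT$.

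\smallskip\noindent
Thus $\gamma_{\bC I}(T_{1,m},T_2,T_3)$ equals $0$ for $m\in S$ and is at least $1$ for $m\notin S$.
\end{thm}

\begin{proof}
Replacing $Q$ by $-RQ$, we may write the function in question as $RF$, where
$$
F(z)=A(\varphi_{m,z})+T_2Q(z)T_3 .
$$
If $m\in S$, take $q$ from Theorem \ref{T:core}(2), and define $Q(z)$ as in Proposition \ref{P:char}(2) with $\varphi=\varphi_{m,z}$. Then $Q\in RH^\infty$ and $\det(I-\lambda F(z))\equiv1$. This proves (1).

Suppose that $r(F(z))\le1/R$ on $\bD$. The coefficients of $\det(I-\lambda F(z))$ then satisfy
$$
|c_i(z)|\le\binom Ni R^{-i}\le\eta/2\qquad(i\ge1,\ z\in\bD).
$$
If $Q\in RH^\infty$ and $r(F(z))\le1/R$ on $\bT$, the same estimate holds by the maximum principle. By Proposition \ref{P:char}(1), $x_0(z)$ has no zero in $\bD$, and the holomorphic functions $q_i=x_i/x_0$ make $f(m,z,q(z))$ zero-free on $\bD$. Hence $m\in S$ by Theorem \ref{T:core}. This proves (2).
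\end{proof}

\begin{remark}
Padding the data with zeros gives the same theorem for every block-diagonal structure which contains a repeated scalar block of size at least $N$. Multiplying $T_{1,m}$ by a constant replaces the lower bound $1$ by any prescribed number.
\end{remark}

\subsection{Consequences for solvability criteria}
Recall that a compact set $\Omega\subset\bC^k$ is a {\em spectral set} for a commuting tuple $\bfT$ if it contains the joint spectrum of $\bfT$ and $\|h(\bfT)\|\le\sup_\Omega|h|$ for all rational $h$ without singularities on $\Omega$. It is a {\em complete spectral set} if the same holds for matrix-valued $h$. By Arveson's theorem \cite{Arveson}, the latter is equivalent to the existence of a normal boundary dilation.

\begin{corollary}\label{C:none}
Let $S$ be recursively enumerable but not recursive. For the sequence of problems {\rm (NP)} in Theorem \ref{T:NP}, and for the sequence of problems {\rm (MM)} in Theorem \ref{T:MM}, the following statements hold.
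\begin{enumerate}
\item No algorithm decides whether the $m$-th problem is solvable. In the case of {\rm (MM)}, no algorithm computes the optimal value to within $1/3$.
\item Among all data of the given size and degree, the solvable data do not form a semialgebraic set. Hence solvability is not equivalent to any finite system of matrix equations, inequalities and rank conditions, even with auxiliary unknowns.
\item There is no computable function $D$ such that the $m$-th problem, whenever it is solvable, has a solution in $RH^\infty$ with entries of degree at most $D(m)$.
\item No algorithm produces compact semialgebraic sets $\Omega_{m,j}$ and commuting matrix tuples $\bfT_{m,j}$, described by algebraic numbers, such that the $m$-th problem is solvable exactly when $\Omega_{m,j}$ is a spectral set for $\bfT_{m,j}$ for all $j=1,2,\dots$. The same holds for complete spectral sets.
\end{enumerate}
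\end{corollary}

\begin{proof}
Statement (1) is immediate. For (2), recall that the data are rational functions of $m$. A semialgebraic subset of the line contains either finitely many or all but finitely many positive integers, so $S$ would be recursive. For (3), note that the existence of a solution of given degree is a first-order sentence over the real field, and so can be decided by \cite{Tarski}.

For (4), containment of the joint spectrum in $\Omega_{m,j}$ can be decided by \cite{Tarski}. If one of the norm inequalities fails, it fails for a function $h$ with coefficients in $\bQ(i)$, and for each such $h$ this too can be decided. A search through all $j$ and $h$ would therefore terminate exactly when $m\notin S$. Then both $S$ and its complement would be recursively enumerable, which is impossible.
\end{proof}

\section{Simultaneous stabilization}\label{S:SS}

The same construction applies when the uncertainty ranges over a finite set. We work in discrete time, with $z$ as the delay. A \textbf{plant} is a real rational matrix function which is holomorphic at $0$. It can be written as $\bfN\bfD^{-1}$ with right coprime matrix polynomials, meaning that $\sbm{\bfD(z)\\\bfN(z)}$ is injective for every $z\in\bC$. Plants $\bfN_j\bfD_j^{-1}$ are \textbf{simultaneously stabilizable} if there are $Y_1,Y_2\in RH^\infty$, with $Y_1(0)$ invertible, such that every $Y_1\bfD_j-Y_2\bfN_j$ is invertible at all points of $\overline\bD$. The common controller is then $Y_1^{-1}Y_2$ (see \cite{Vid}).

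We need the following higher-dimensional form of (F2).
\begin{enumerate}
\item[(F4)] (See \cite{Green} and \cite[Section 3.10]{Kob}.) The complement of $2N+1$ hyperplanes in general position in projective $N$-space is complete hyperbolic. In particular, the holomorphic maps from $\bD$ into this complement which take a given value at $0$ carry $\overline{\bD_{1/2}}$ into a fixed compact subset of it.
\end{enumerate}

\begin{thm}\label{T:SS}
There is a computable sequence of finite families of plants, with rational coefficients and with the number and size of the plants independent of $m$, such that the $m$-th family is simultaneously stabilizable if and only if $m\in S$.
\end{thm}

\begin{proof}
We keep the notation of Section \ref{S:MM}. Let $R'\ge2$ be an integer, to be chosen independently of $m$. We use two kinds of pairs of matrix polynomials in $z$.

The pairs of the first kind are
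$$
\big(\bfD(jR'z),\ \bfN_{\varphi_{m,z}}(jR'z)\big),\qquad j=0,1,\dots,2N .
$$
They are coprime, because $1+\lambda^{n_0+2}$ and $\lambda^2$ have no common zero. Each equals $(I,0)$ at $z=0$, and the pair with $j=0$ equals $(I,0)$ identically.

For the second kind, consider the functions $x_0$, $x_i$ and $x_i-x_0$ ($i\in J$) of the matrix $Q$. Each has the form $l^\top Qe$, where $e$ is the first basis vector and $l\neq0$ is an integer vector. Choose a rational vector $h$ with $l^\top h=1$, and take the constant pair $(I-hl^\top,-el^\top)$. It is coprime, and
$$
\det(I-hl^\top+Qel^\top)=l^\top Qe .
$$

Enumerate all these pairs as $(\bfD_j,\bfN_j)$. Let $Q_0$ be a constant rational matrix with $x_0=1$ and $x_i=2$ for $i\in J$. Then every $\bfD_j-Q_0\bfN_j$ is invertible at $0$, and we take the plants $\bfN_j(\bfD_j-Q_0\bfN_j)^{-1}$. The pair $(I,0)$ forces $Y_1$ to be invertible on $\overline\bD$. Putting $Q=Q_0+Y_1^{-1}Y_2$, we see that the plants are simultaneously stabilizable if and only if there is $Q\in RH^\infty$ such that the functions
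\begin{equation}\label{units}
\chi_{\varphi_{m,z},Q(z)}(jR'z)\quad(0\le j\le2N),\qquad x_0,\quad x_i,\quad x_i-x_0\quad(i\in J)
\end{equation}
have no zeros in $\overline\bD$.

If $m\in S$, the function $Q$ constructed in the proof of Theorem \ref{T:MM}(1) has this property. Indeed $\chi\equiv1$, $x_0=1$, and $x_i=q_i$ omits $0$ and $1$ for $i\in J$.

Conversely, let $Q$ have this property, and consider the polynomials
$$
p_z(\zeta)=1+\sum_{i=1}^Nc_i(z)(R'z)^i\zeta^i .
$$
The map $z\mapsto p_z$ avoids the hyperplanes $\{p\colon p(j)=0\}$, $0\le j\le2N$, in the projective space of polynomials of degree at most $N$. These are in general position, and $p_0=1$. By (F4), the coefficients of $p_z$ are bounded for $|z|\le1/2$ by a constant $C$ depending only on $N$. Hence $|c_i(z)|\le2C/R'$ for $|z|=1/2$, and so also on $\bD_{1/2}$.

Choose $R'\ge4C/\eta$. By \eqref{units}, the functions $q_i=x_i/x_0$ are holomorphic on $\bD$, and those with $i\in J$ omit $0$ and $1$. By Proposition \ref{P:char}(1), $f(m,z,q(z))$ has no zero in $\bD_{1/2}$. Theorem \ref{T:core}(3) now gives $m\in S$.
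\end{proof}

\noindent
\textbf{Epilogue.} The matrices constructed here have fixed but very large size, and we have made no attempt to reduce it. The results do not conflict with the criteria known for the symmetrized bidisk and the tetrablock; they show that such criteria cannot exist for all structures. Our method does not settle (NP) or (MM) when $\cE$ is the algebra of all diagonal $N\times N$ matrices, which is the most direct generalization of the tetrablock structure. Nor does it settle the decidability of simultaneous stabilization for three scalar plants.

\end{document}
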